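\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\bdy}{\partial}
\newcommand{\CC}{\mathcal C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}

\title[Strongly irreducible splittings in finite covers]{Strongly Irreducible Heegaard Splittings in Finite Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed hyperbolic $3$-manifold has a finite cover with strongly irreducible Heegaard splittings of arbitrarily large genus. The genus of the first splitting can be made an arbitrarily small fraction of the degree, so every closed hyperbolic $3$-manifold has zero strong Heegaard gradient.
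\end{abstract}
\maketitle

\section{Introduction}

All manifolds below are orientable, and $M$ always stands for a closed, connected, hyperbolic 3-manifold. A Heegaard surface is {\it strongly irreducible} if each compressing disk on one side of it meets each compressing disk on the other. Waldhausen \cite{Waldhausen} asked whether a closed 3-manifold has only finitely many unstabilized Heegaard splittings. Li \cite{Li} proved that this is so for non-Haken manifolds, while Casson and Gordon found Haken manifolds with strongly irreducible splittings of unbounded genus (see \cite{MoriahSchultens}). By Agol's theorem \cite{Agol}, $M$ has a Haken finite cover. We show that it has a finite cover which behaves like the Casson--Gordon examples:

\begin{thm}
\label{t:main}
Let $M$ be a closed hyperbolic 3-manifold and let $\kappa>0$. Then there is a finite cover $M' \to M$, of some degree $d$, containing strongly irreducible Heegaard surfaces $S_0,S_1,S_2,\dots$ whose genera form an increasing arithmetic progression. Moreover, $-\chi(S_0)<\kappa d$.
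\end{thm}

Let $\chi_-^{sh}(M)$ be the least value of $-\chi(S)$ over the strongly irreducible Heegaard surfaces $S$ of $M$, or $\infty$ if there are none. Lackenby \cite{Lackenby1} defined the {\it strong Heegaard gradient} of $M$ to be $\liminf \chi_-^{sh}(M_i)/d_i$, taken over the finite covers $M_i$, where $d_i$ is the degree. His strong Heegaard gradient conjecture asserts that this number is positive for every $M$. In fact it is positive for none, even if one considers only covers with large injectivity radius:

\begin{cor}
\label{c:gradient}
Every closed hyperbolic 3-manifold $M$ has a tower of finite covers $M \leftarrow M_1 \leftarrow M_2 \leftarrow \cdots$, with injectivity radius tending to infinity, such that $\chi_-^{sh}(M_i)/d_i \to 0$.
\end{cor}

Further manifolds with strongly irreducible splittings of unbounded genus were given by Kobayashi \cite{Kobayashi}, Lustig--Moriah \cite{LustigMoriah}, and Moriah--Schleimer--Sedgwick \cite{MSS}. Strongly irreducible splittings of surface bundles were studied by Bachman--Schleimer \cite{BachmanSchleimer}, who also report examples of high genus due to Agol. In such constructions the manifold is built to suit the splitting, typically by twisting many times along a curve in the Heegaard surface. That device is not available among the covers of a given manifold, and we know of no earlier proof that every $M$ has a finite cover with even one strongly irreducible splitting. In support of his conjecture, Lackenby verified it for the cyclic covers dual to a fixed homology class and for congruence covers of arithmetic manifolds \cite{Lackenby1}. He also showed that $\chi_-^{sh}(M_i)/\sqrt{d_i}$ is bounded away from zero for regular covers \cite{Lackenby2}. We do not claim that our covers are regular, and we obtain no bound on their degrees.

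The form of our criterion for strong irreducibility follows Bachman, Derby-Talbot and Sedgwick \cite{BDTS}. They view strong irreducibility as disconnectedness of a disk complex, and admit boundary compressions as vertices alongside compressions. They then position the surface so that the complex of one tetrahedron is disconnected and the complexes of all the others are empty. Our surfaces have a similar structure. We build a single exceptional piece, in which compressions and boundary compressions on opposite sides must cross, and surround it by products that contribute no disks. Because boundary compressions are accounted for, the same piece works in any fibration that contains it, and we place it in infinitely many fibrations of one cover.

The exceptional pieces, called blocks, are defined in Section 2. Section 3 passes from a block to a Heegaard surface, and Section 4 reduces the crossing property to conditions on lines in the hyperbolic plane. In Section 5 we meet those conditions in an infinite cover, and in Section 6 in a finite one.

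\section{Blocks, Relative Disks and Gates}

A {\it curve} is a homotopically non-trivial simple closed curve. If $A$ is a subsurface of $X$, we write $X-A$ for the closure of its complement. A subsurface is {\it incompressible} if its boundary components are curves in this sense.

\begin{dfn}
A {\it block} is a compact, connected surface $X$ together with curves $c_0,c_1,c_2,c_3$ in its interior, any two of which are disjoint, except possibly $c_0$ and $c_3$. We fix annular neighborhoods $A_j$ of the $c_j$ with the same disjointness properties.
\end{dfn}

\begin{dfn}
The {\it halves} of a block are
\[P_-=(X-A_1)\times[-1,0] \qquad \mbox{and} \qquad P_+=(X-A_2)\times[0,1].\]
The boundary of $P_-$ consists of
\begin{enumerate}
\item the {\it frontier annuli} $A_0\times\{-1\}$, $A_2\times\{0\}$ and $\bdy X\times[-1,0]$;
\item the {\it side annuli} $\bdy A_1\times[-1,0]$;
\item the {\it outer surface} $(X-A_0-A_1)\times\{-1\}$;
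\item the {\it middle surface} $\Sigma=(X-A_1-A_2)\times\{0\}$.
\end{enumerate}
Reflecting the interval and replacing each index $j$ by $3-j$ gives the corresponding decomposition of $\bdy P_+$. The two halves share $\Sigma$.
\end{dfn}

The next definition describes the compressing and $\bdy$-compressing disks, pulled tight, for the part of $\bdy P_\pm$ outside the frontier annuli.

\begin{dfn}
A {\it relative disk} is a properly embedded disk $D$ in $P_-$ or $P_+$ such that $\bdy D$ meets the frontier annuli in at most one arc, and the rest of $\bdy D$ is a non-empty union of essential arcs in the side annuli, the outer surface and the middle surface. Arcs of the last two kinds are the {\it outer arcs} and {\it middle arcs} of $D$.
\end{dfn}

\begin{dfn}
A block is {\it locked} if, for all relative disks $D_-\subset P_-$ and $D_+\subset P_+$, some middle arc of $D_-$ and some middle arc of $D_+$ cannot be made disjoint by proper isotopies in $\Sigma$.
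\end{dfn}

Thus in a locked block no edge of the relative disk complex joins the two sides. This is the property that the exceptional tetrahedron has in \cite[Section 5]{BDTS}.

We will recognize locked blocks in the universal cover of a closed surface $G$ of genus at least two. Its circle at infinity $S^1$ does not depend on the choice of hyperbolic metric. A {\it line} is a pair of distinct points of $S^1$, and two lines {\it cross} if their points alternate. A lift of a curve determines a line, for which we use the same name. Once a metric is chosen, we identify lines with geodesics.

\begin{dfn}
Positive constants $\epsilon,R,L$ are {\it admissible} if $L>2R$ and, for each geodesic $y$ in the hyperbolic plane, every half-plane at distance at least $L/2$ from $y$ projects orthogonally into an interval of $y$ of length $\epsilon/2$. A {\it sector} of $y$ is the set of points that lie on a given side of $y$, are at distance at least $R$ from $y$, and project into a given interval of length $\epsilon$.
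\end{dfn}

For given $\epsilon$ and $R$, any sufficiently large $L$ is admissible.

\begin{dfn}
\label{d:gates}
Let $X$ be a block which is an incompressible subsurface of $G$. A {\it system of gates} assigns to each lift $y$ of $c_1$ or $c_2$, equivariantly under $\pi_1(G)$, a set of lines that neither cross $y$ nor share a point with it. The {\it shadow} of such a gate is the closed arc of $S^1$ that it cuts off on the side away from $y$.

The gates {\it guard} $c_1$ if, for some hyperbolic metric on $G$ and some admissible constants, every lift $y$ of $c_1$ satisfies:
\begin{enumerate}
\item[(a)] each lift of $c_1$, $c_2$ or $\bdy X$, other than $y$, is at distance at least $L$ from $y$;
\item[(b)] each sector of $y$ is separated from $y$ by a gate of $y$ or by a lift of $c_0$.
\end{enumerate}
They {\it guard} $c_2$ if the same holds, possibly in another metric, with each $c_j$ replaced by $c_{3-j}$.
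\end{dfn}

\begin{dfn}
\label{d:interlock}
The gates {\it interlock} if the following holds for every gate $s$ of a lift $y$ of $c_1$ and every gate $s'$ of a lift $y'$ of $c_2$. There are $h\in\pi_1(G)$ and four disjoint arcs of $S^1$ that contain, in cyclic order, the endpoints of $y$, the endpoints of $hy'$, the shadow of $s$, and the shadow of $hs'$.
\end{dfn}

The proof of Theorem \ref{t:main} has the following shape. Proposition \ref{p:subgroup} finds gates in an infinite cover of a surface bundle. Proposition \ref{p:cover} carries them to a finite cover, where they lock a block by Proposition \ref{p:gates}, and puts this block in infinitely many fibers. Proposition \ref{p:splitting} turns each of these fibers into a strongly irreducible Heegaard surface.

\section{The Heegaard surface: a locked block implies strong irreducibility}

For an orientation-preserving homeomorphism $\psi$ of a closed, connected surface $G$, let
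\[M_\psi=G\times[-1,1]\,/\,(p,-1)\sim(\psi(p),1).\]

\begin{pro}
\label{p:splitting}
Let $X$ be a locked block which is an incompressible subsurface of $G$. Suppose that $c_0,\dots,c_3$ are linearly independent in $H_1(G;\ZZ/2)$, and that $\psi(c_j)$ is isotopic to $c_{j+2}$ for $j=0,1$. Then $M_\psi$ has a strongly irreducible Heegaard surface $S$ with $\chi(S)=2\chi(G)$.
\end{pro}

We construct $S$ and then prove the proposition in two lemmas. Isotope $\psi$ so that $\psi(A_0)=A_2$ and $\psi(A_1)=A_3$, and set
\begin{align*}
V&=\big((G-A_1)\times[-1,0]\big)\cup\big(A_2\times[0,1]\big),\\
W&=\big(A_1\times[-1,0]\big)\cup\big((G-A_2)\times[0,1]\big).
\end{align*}
Note that $A_2\times\{1\}$ is glued to $A_0\times\{-1\}$, and $A_3\times\{1\}$ to $A_1\times\{-1\}$. The common boundary $S$ of $V$ and $W$ consists of the surfaces $(G-A_1-A_2)\times\{0\}$ and $(G-A_0-A_1)\times\{-1\}$, joined by the annuli $\bdy A_1\times[-1,0]$ and $\bdy A_2\times[0,1]$. Hence $\chi(S)=2\chi(G)$. Reflecting the interval, inverting $\psi$ and replacing $j$ by $3-j$ exchanges $V$ and $W$, so it is enough to argue for $V$.

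\begin{lem}
\label{l:handlebody}
$V$ and $W$ are handlebodies.
\end{lem}

\begin{proof}
The disjoint curves $c_0,c_1,c_2$ are homologically independent, so their complement in $G$ is connected. There is therefore a properly embedded arc $\delta\subset G-A_1$ that misses $A_0$ and crosses $A_2$ once. In the handlebody $(G-A_1)\times[-1,0]$, a regular neighborhood of $(\delta\times[-1,0])\cup(A_2\times\{0\})$ is a solid torus $T$ in which $A_2\times\{0\}$ is longitudinal. It is cut off by a disk $\Delta$, and on the other side of $\Delta$ is a handlebody $Y$ containing $A_0\times\{-1\}$.

Cutting $V$ along $\Delta$ leaves $Y$ with the solid torus $T\cup(A_2\times[0,1])$ attached along a longitudinal annulus. This is homeomorphic to $Y$, so $V$ is a handlebody.
\end{proof}

\begin{lem}
\label{l:outermost}
Every compressing disk $D$ for $S$ in $V$ can be isotoped so that $\bdy D$ meets $\bdy\Sigma$ minimally and $D$ contains a relative disk of $P_-$. The same holds for $W$ and $P_+$.
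\end{lem}

\begin{proof}
The frontier annuli of $P_-$ are properly embedded and incompressible in $V$. They cut $V$ into $P_-$, the tube $A_2\times[0,1]$, and the product $(G-X)\times[-1,0]$. Let $\Theta\subset S$ be the union of the boundaries of the frontier annuli and the side annuli. This is a family of disjoint curves containing $\bdy\Sigma$, and each component of $S$ cut along $\Theta$ is $\pi_1$-injective in $M_\psi$. In particular $\bdy D$ cannot miss $\Theta$.

Isotope $D$ so that $\bdy D$ meets $\Theta$ minimally. Then $\Theta$ cuts $\bdy D$ into essential arcs. Keeping $\bdy D$ fixed, remove all loops of intersection between $D$ and the frontier annuli. If no intersection remains, then $\bdy D$ crosses a side annulus, so $D$ lies in $P_-$ and is a relative disk.

Otherwise let $D'\subset D$ be an outermost subdisk, bounded by an arc in a frontier annulus and an arc $\alpha\subset\bdy D$. It cannot lie in the tube, since an essential arc of $\bdy A_2\times[0,1]$ has its ends on different frontier annuli. Nor can it lie in $(G-X)\times[-1,0]$, since its projection would homotope the essential arc $\alpha$ of $G-X$ into $\bdy X$. Hence $D'$ is a relative disk of $P_-$.
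\end{proof}

Suppose now that $D\subset V$ and $E\subset W$ are disjoint compressing disks. Their boundaries can be isotoped, remaining disjoint, to meet $\bdy\Sigma$ minimally. Up to proper isotopy, the arcs in which a curve meets $\Sigma$ do not depend on which minimal position is used. So the relative disks given by Lemma \ref{l:outermost} have middle arcs that can be made disjoint. This is impossible in a locked block, and Proposition \ref{p:splitting} is proved.

\section{The hyperbolic plane: interlocking gates imply a locked block}

\begin{pro}
\label{p:gates}
Let $X\subset G$ be a block with a system of gates that guard $c_1$ and $c_2$ and interlock. Then $X$ is locked.
\end{pro}

The conclusion concerns $X$ alone, so it will remain true when $X$ is placed in another closed surface. The proof rests on the principle that the top and bottom of a disk in a product stay close to each other, versions of which appear in \cite{LiImages} and \cite{MasurSchleimer}. Interlocking then plays the part of the Casson--Gordon rectangle condition.

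Use the metric and constants with which the gates guard $c_1$. If lines $y$ and $y'$ are at distance at least $L$, let $B(y,y')$ be the closed half-plane that contains $y'$ and is bounded by the perpendicular bisector of their common perpendicular. It is at distance at least $L/2>R$ from $y$, and so it lies in a sector of $y$.

\begin{dfn}
A {\it chain} is a sequence of lines $y_0,\dots,y_k$, $k\ge1$, in which consecutive terms are at distance at least $L$. A term $y_i$ with $0<i<k$ is {\it sharp} if $B(y_i,y_{i-1})$ meets $B(y_i,y_{i+1})$.
\end{dfn}

\begin{lem}
\label{l:chain}
If $y_i$ is sharp, then $y_{i-1}$ and $y_{i+1}$ lie in a common sector of $y_i$. If no term is sharp, then $y_k\subset B(y_0,y_1)$ and $y_0\subset B(y_k,y_{k-1})$, and in particular $y_k\ne y_0$.
\end{lem}

\begin{proof}
At a sharp term the two half-planes lie on the same side of $y_i$, and they project to overlapping intervals of length at most $\epsilon/2$. This gives the first statement. If $y_i$ is not sharp, then $B(y_i,y_{i+1})$ lies in the complement of $B(y_i,y_{i-1})$, and hence in $B(y_{i-1},y_i)$. With no sharp terms these half-planes are nested, so $y_k\subset B(y_0,y_1)$. Reversing the chain gives the other inclusion.
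\end{proof}

\begin{lem}
\label{l:passes}
Every relative disk $D\subset P_-$ has a middle arc, some lift of which joins a lift $y$ of $c_1$ to a line whose endpoints are in the shadow of a gate of $y$. The same holds for $P_+$ and $c_2$.
\end{lem}

\begin{proof}
Project $D$ to $G$ and lift it to the universal cover. Middle and outer arcs alternate along $\bdy D$, separated by arcs in the side annuli. Recording the lifted annuli and lifted components of $\bdy X$ on which they end, we obtain a sequence
\[z=y_0,\ y_1,\ \dots,\ y_q,\ y_{q+1}=z,\]
where $y_1,\dots,y_q$ are lifts of $c_1$. If $\bdy D$ meets a frontier annulus, then $z$ is the corresponding lift of $c_0$, $c_2$ or $\bdy X$. If not, $z$ is a lift of $c_1$. The arcs are essential, so consecutive terms are distinct lifts, and $q\ge1$. Each $y_i$ with $1\le i\le q$ is joined to one of its neighbors by a middle arc and to the other by an outer arc. Outer arcs cross no lift of $c_0$.

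Suppose first that some $y_i$ has both neighbors in a common sector. Because of the outer arc, no lift of $c_0$ separates this sector from $y_i$. By condition (b) of Definition \ref{d:gates} a gate does, and the middle arc at $y_i$ is as required. So we may assume there is no such $y_i$.

If $z$ is not a lift of $c_0$, then the whole sequence is a chain by condition (a). It has no sharp term and it closes up, contradicting Lemma \ref{l:chain}.

Hence $z$ is a lift of $c_0$, and the first and last arcs are outer. It follows that $q\ge2$, and that the arcs from $y_1$ to $y_2$ and from $y_{q-1}$ to $y_q$ are middle arcs. The chain $y_1,\dots,y_q$ has no sharp term, so
\[y_q\subset B(y_1,y_2) \qquad\mbox{and}\qquad y_1\subset B(y_q,y_{q-1}).\]
In particular $y_1\neq y_q$, and their common perpendicular $\sigma$ has length at least $L>2R$. Both lines are joined to $z$ by outer arcs, so no lift of $c_0$ other than $z$ separates them. Thus $\sigma$ crosses the lifts of $c_0$ at most once. After reversing the sequence if necessary, it crosses none within distance $R$ of $y_1$.

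Take a sector of $y_1$ that contains $B(y_1,y_2)$. It contains $y_q$, and so it contains the point of $\sigma$ at distance $R$ from $y_1$. No lift of $c_0$ separates this point from $y_1$. By (b), the sector is separated from $y_1$ by a gate, and the middle arc from $y_1$ to $y_2$ is as required.

The argument for $P_+$ is the same, in the metric with which the gates guard $c_2$.
\end{proof}

To finish the proof of Proposition \ref{p:gates}, let $D_\pm\subset P_\pm$ be relative disks, and let $\alpha$ and $\beta$ be arcs properly isotopic in $\Sigma$ to the middle arcs given by Lemma \ref{l:passes}. A lift $\tilde\alpha$ joins a lift $y$ of $c_1$ to a line $z$ in the shadow of a gate $s$. A lift $\tilde\beta$ joins a lift $y'$ of $c_2$ to a line $z'$ in the shadow of a gate $s'$. Let $h$ be as in Definition \ref{d:interlock}. The lines $y,hy',z,hz'$ have their endpoints in four disjoint arcs of $S^1$, in this cyclic order. Therefore the union of $\tilde\alpha$ with the lifted annuli or boundary curves at its two ends separates $hy'$ from $hz'$. The arc $h\tilde\beta$ lies over $\Sigma$, so it can cross this union only by meeting $\tilde\alpha$. Hence $\alpha\cap\beta\ne\emptyset$, and $X$ is locked.

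\section{The circle at infinity: every fibration has a subgroup with interlocking gates}

In this section $M$ fibers over the circle, with fiber $F$ and pseudo-Anosov monodromy $\phi$. Let $\pi=\pi_1(M)$, and let $\omega:\pi\to\ZZ$ be the surjection with kernel $\pi_F=\pi_1(F)$. We call $\omega(g)$ the {\it height} of $g$. An element of height $k$ acts on the universal cover $\tilde F\times\RR$ of $M$ by $(p,r)\mapsto(f(p),r+k)$, where $f$ is a lift of $\phi^k$. In this way $\pi$ acts on the circle at infinity $S^1$ of $\tilde F$.

\begin{pro}
\label{p:subgroup}
For every sufficiently large $N$ there are
\begin{itemize}
\item a finitely generated free subgroup $H<\pi$ with $\omega(H)=2N\ZZ$, and an element $t\in H$ of height $2N$;
\item lifts $\ell_0,\dots,\ell_3$ of four pairwise non-isotopic curves in $F$, with $t\ell_0=\ell_2$ and $t\ell_1=\ell_3$, such that the stabilizer of $\ell_j$ in $\pi_F$ is generated by an element $\gamma_j\in H$;
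\item hyperbolic metrics $m_1,m_2$ on $F$, admissible constants, and a $\gamma_i$-invariant set of gates for $\ell_i$, $i=1,2$,
\end{itemize}
with the following properties, where $H_F=H\cap\pi_F$.
\begin{enumerate}
\item No $H_F$-translate of $\ell_0$ or $\ell_3$ crosses $\ell_1$ or $\ell_2$.
\item For $i=1,2$, each $H_F$-translate of $\ell_1$ or $\ell_2$, other than $\ell_i$, is at $m_i$-distance at least $L$ from $\ell_i$.
\item In $m_1$, each sector of $\ell_1$ is separated from $\ell_1$ by a gate or by an $H_F$-translate of $\ell_0$. In $m_2$, the same holds for $\ell_2$ and $\ell_3$.
\item Each gate of $\ell_1$ and each gate of $\ell_2$ satisfy Definition \ref{d:interlock} with some $h\in H_F$.
\item Some homomorphism $\theta:H\cap\omega^{-1}(4N\ZZ)\to(\ZZ/2)^4$ takes $\gamma_0,\dots,\gamma_3$ to a basis.
\end{enumerate}
\end{pro}

We obtain $H$ by playing ping-pong on $S^1$. Fix a hyperbolic metric $m_1$ on $F$. Let $\Lambda^+$ and $\Lambda^-$ be the preimages in $\tilde F$ of the attracting and repelling geodesic laminations of $\phi$. As sets of lines, both are $\pi$-invariant. We use the following standard facts \cite{CassonBleiler}.

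The complementary regions of $\Lambda^\pm$ are finite-sided ideal polygons, and each half-leaf projects to a dense subset of its lamination in $F$. Call a leaf {\it regular} if it is not a side of a complementary region. Regular leaves are dense, and each is approximated from both sides by other regular leaves. A regular leaf shares no endpoint with another leaf. No leaf of $\Lambda^+$ shares an endpoint with a leaf of $\Lambda^-$, and no leaf shares an endpoint with a lift of a curve. Each lift of a curve crosses both laminations, and each leaf of one lamination crosses the other. Finally, an element of height $k$ multiplies the $\Lambda^-$-measure of an arc by $\lambda^k$, where $\lambda>1$.

\begin{lem}
\label{l:neighborhoods}
If $\xi\in S^1$ is not an endpoint of a leaf of $\Lambda^+$, then regular leaves of $\Lambda^+$ cut off arbitrarily small neighborhoods of $\xi$. The same holds for $\Lambda^-$.
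\end{lem}

\begin{proof}
The leaves that separate a fixed complementary region from $\xi$ are nested. If they do not shrink to $\xi$, then either there are none or, since $\Lambda^+$ is closed, there is a last one, which is isolated on the side of $\xi$. In both cases some complementary region is separated from $\xi$ by no leaf. But $\xi$ is not a vertex of this polygon, so one of its sides separates it from $\xi$. Hence the leaves shrink to $\xi$, and we may replace them by nearby regular leaves.
\end{proof}

A {\it neighborhood} of a line will mean a pair of open arcs of $S^1$, with disjoint closures, one around each endpoint. We say that $g$ {\it carries} a neighborhood $U'$ to a neighborhood $U$ if it maps the two components of $S^1-U'$ into different components of $U$. In that case $g^{-1}$ carries $U$ to $U'$.

\begin{lem}
\label{l:carry}
Let $U$ be a neighborhood of a leaf $a$ of $\Lambda^+$, and $U'$ a neighborhood of a regular leaf $r$ of $\Lambda^-$. For every sufficiently large $N$, some element of height $N$ carries $U'$ to $U$.
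\end{lem}

\begin{proof}
Choose leaves $r_1,r_2$ of $\Lambda^-$, close to $r$ and on either side of it, with endpoints in $U'$, and a segment $\tau$ of a leaf of $\Lambda^+$ running from $r_1$ to $r_2$. By Lemma \ref{l:neighborhoods} there are leaves $u_1,u_2$ of $\Lambda^-$ that cut off neighborhoods of the two ends of $a$, with closures inside the two components of $U$.

The leaves of $\Lambda^+$ that cross both $u_1$ and $u_2$ form a non-empty open set. By compactness and the density of half-leaves, every sufficiently long segment of a leaf of $\Lambda^+$ has a $\pi_F$-translate that crosses both $u_1$ and $u_2$. For $g$ of height $N$, let $g\tau$ be the segment of the image leaf between $gr_1$ and $gr_2$. Its $\Lambda^-$-measure, and hence its length, tends to infinity with $N$. So for large $N$ we can choose $g$ such that $g\tau$ crosses $u_1$ and $u_2$.

Leaves of $\Lambda^-$ do not cross, so $gr_1$ and $gr_2$ lie beyond $u_1$ and $u_2$, in some order. The components of $S^1-U'$ lie beyond $r_1$ and $r_2$, and so they are mapped into different components of $U$.
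\end{proof}

Fix a lift $\ell$ of a curve in $F$, and a generator $\gamma$ of its stabilizer in $\pi_F$. Lemma \ref{l:neighborhoods} applies to each point of $S^1$ for at least one of the two laminations. The complement in $S^1$ of the endpoints of $\ell$ is compact modulo $\gamma$. Hence there are finite, non-empty sets $\CC^\pm$ of regular leaves of $\Lambda^\pm$, disjoint from $\ell$, such that the open arcs they cut off away from $\ell$, together with all $\gamma$-translates, cover this complement. By compactness again, there are admissible constants such that
\begin{itemize}
\item[$(*)$] each sector of $\ell$ is separated from $\ell$ by a $\gamma$-translate of a member of $\CC^+\cup\CC^-$.
\end{itemize}

We now form a graph with two vertices $v_1,v_2$. Each oriented edge $e$ is either {\it ascending} or {\it descending}, and its reverse $\bar e$ is of the other kind. It has a {\it chord} $C(e)$, which is a regular leaf of $\Lambda^+$ if $e$ ascends and of $\Lambda^-$ if $e$ descends. The ascending edges are as follows.
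\begin{itemize}
\item For each $s\in\CC^+$ and $s'\in\CC^-$ there is a {\it gate edge} $e$ from $v_1$ to $v_2$. The chord $C(e)$ separates $\ell$ from $s$, and $C(\bar e)$ separates $\ell$ from $s'$.
\item For each $w\in\CC^+$ there is a {\it wall edge} $e$ from $v_2$ to $v_1$. The chord $C(e)$ separates $\ell$ from $w$, and $C(\bar e)$ crosses $\ell$.
\item For each $w\in\CC^-$ there is a {\it wall edge} $e$ from $v_2$ to $v_1$. The chord $C(e)$ crosses $\ell$, and $C(\bar e)$ separates $\ell$ from $w$.
\end{itemize}
There are uncountably many choices for each chord, so we may take them in distinct $\gamma$-orbits. All $\gamma$-translates of all their endpoints are then distinct. Choose neighborhoods $U(e)$ of the chords so small that
\begin{enumerate}
\item[(i)] all $\gamma$-translates of all their component arcs are disjoint from each other and from the endpoints of $\ell$;
\item[(ii)] if $C(e)$ was chosen to separate $\ell$ from a member of $\CC^\pm$, then $U(e)$ misses the shadow of that member;
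\item[(iii)] a line with both endpoints in one component of $U(e)$ is at distance at least $L$ from $\ell$.
\end{enumerate}
Let $N$ be large. By Lemma \ref{l:carry}, for each ascending edge $e$ we can choose $g_e$ of height $N$ that carries $U(\bar e)$ to $U(e)$. Put $g_{\bar e}=g_e^{-1}$.

\begin{dfn}
A {\it path} is an edge path $e_1,\dots,e_k$ in the graph, starting at a specified vertex, together with integers $n_0,\dots,n_k$. Its {\it label} is
\[g=\gamma^{n_0}g_{e_1}\gamma^{n_1}\cdots g_{e_k}\gamma^{n_k},\]
its {\it height} is $\omega(g)$, and its {\it line} is $g\ell$. It is {\it reduced} if $n_i\ne0$ whenever $e_{i+1}=\bar e_i$, and {\it monotone} if its edges all ascend or all descend.
\end{dfn}

Any path can be reduced by cancellations, which do not change its label.

\begin{lem}
\label{l:pingpong}
The line of a reduced path with $k\ge1$ has its endpoints in $\gamma^{n_0}U(e_1)$. If they lie in different components of this set, then the path is monotone and $C(\bar e_k)$ crosses $\ell$. If the line crosses $\ell$, then in addition $C(e_1)$ crosses $\ell$.
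\end{lem}

\begin{proof}
Let $x_i=g_{e_i}\gamma^{n_i}\cdots g_{e_k}\ell$. The endpoints of $\ell$ miss $U(\bar e_k)$. So those of $x_k$ lie in $U(e_k)$, in different components exactly when $C(\bar e_k)$ crosses $\ell$.

Suppose the endpoints of $x_{i+1}$ lie in $U(e_{i+1})$. Since the path is reduced, $\gamma^{n_i}U(e_{i+1})$ misses $U(\bar e_i)$, and so the endpoints of $x_i$ lie in $U(e_i)$. They lie in different components only if those of $x_{i+1}$ do and $\gamma^{n_i}C(e_{i+1})$ crosses $C(\bar e_i)$. If one of $e_i,e_{i+1}$ ascends and the other descends, then these two leaves belong to the same lamination and cannot cross. The first two statements follow by induction, and the third follows from them and (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:subgroup}]
Let $H$ be the group of labels of closed paths at $v_1$. By Lemma \ref{l:pingpong}, the label of a reduced path with $k\ge1$ moves $\ell$. Thus each element of $H$ is the label of a unique reduced closed path, and $H$ is the fundamental group of a finite graph of groups with infinite cyclic vertex groups and trivial edge groups. In particular it is finitely generated and free.

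Let $t_0$ be the label of an ascending gate edge, and $t$ the label of that edge followed by an ascending wall edge. Closed paths have an even number of edges, so $\omega(H)=2N\ZZ$. Set
\[\ell_0=t^{-1}t_0\ell,\qquad \ell_1=\ell,\qquad \ell_2=t_0\ell,\qquad \ell_3=t\ell,\]
and let $\gamma_j\in H$ be the corresponding conjugates of $\gamma$. These lines cover the images of one curve under four different powers of $\phi$, which are pairwise non-isotopic. Let $m_2$ be the image of $m_1$ under $\phi^N$, so that $t_0^{-1}$ converts $m_2$-distances between lines into $m_1$-distances. The gates of $\ell_1$ are the $\gamma$-translates of members of $\CC^+$. The gates of $\ell_2$ are the images under $t_0$ of the $\gamma$-translates of members of $\CC^-$.

The $H_F$-translates of $\ell_j$ are exactly the lines of paths from $v_1$ of height $(j-1)N$. Their images under $t_0^{-1}$ are the lines of paths from $v_2$ of height $(j-2)N$. We check (1)--(3) for $\ell_1$. The check for $\ell_2$ is the same, with $v_2$ in place of $v_1$ and with ascent and descent exchanged.

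Consider a reduced path from $v_1$ with $k\ge1$. If its height is $0$, it is not monotone. If its height is $N$ and it is monotone, it is a single gate edge, and $C(\bar e_1)$ misses $\ell$. In both cases Lemma \ref{l:pingpong} and (iii) put its line at distance at least $L$ from $\ell$. This proves (2).

A monotone path of height $2N$ begins with a gate edge, whose chord misses $\ell$. A monotone path of height $-N$ is a single reversed wall edge, only one of whose two chords crosses $\ell$. By Lemma \ref{l:pingpong}, no line of a path of either height crosses $\ell$. This proves (1).

Let $w\in\CC^-$, and let $e$ be the reverse of its wall edge, so that $e$ descends from $v_1$. Since $C(\bar e)$ crosses $\ell$, the line $g_e\ell$ has one endpoint in each component of $U(e)$. By (ii) it separates $\ell$ from $w$, and it is an $H_F$-translate of $\ell_0$. Together with $(*)$ this proves (3).

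For (4), invariance under $\gamma_1$ and $\gamma_2$ lets us assume that the gates are $s\in\CC^+$ and $t_0s'$ with $s'\in\CC^-$. Let $e$ be their gate edge, and put $h=g_et_0^{-1}\in H_F$. The endpoints of $\ell$ and the shadow of $s$ lie in different components of $S^1-U(e)$. The endpoints of $\ell$ and the shadow of $s'$ lie in different components of $S^1-U(\bar e)$, so $g_e$ sends them into different components of $U(e)$. The components of $U(e)$ and of its complement are the four arcs required.

For (5), index the coordinates of $(\ZZ/2)^4$ by $j\in\ZZ/4$. Given a closed path with height divisible by $4N$, let the $j$-th coordinate of $\theta$ be the parity of the sum of those $n_i$ for which $e_1,\dots,e_i$ has height congruent to $(j-1)N$ modulo $4N$. This is unchanged by cancellation and additive under concatenation, so it defines a homomorphism. It takes $\gamma_j$ to the $j$-th basis vector.
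\end{proof}

\section{The finite cover: one block lies in infinitely many fibers}

We keep the notation of Section 5.

\begin{pro}
\label{p:cover}
Suppose $M$ fibers over the circle and $b_1(M)\ge2$. For every sufficiently large $N$ there is a finite cover $M'\to M$, of some degree $d$, with fibrations whose fibers $G_0,G_1,\dots$ and monodromies satisfy the hypotheses of Proposition \ref{p:splitting}. The numbers $-\chi(G_n)$ form an increasing arithmetic progression, and $d=2N\chi(G_0)/\chi(F)$.
\end{pro}

We need three results from the literature. The first combines tameness \cite{AgolTame}, \cite{CalegariGabai} with Canary's covering theorem \cite{Canary}.

\begin{thm}
\label{t:tame}
A finitely generated subgroup of $\pi$ is either quasiconvex or the group of a fiber in a finite cover, up to finite index.
\end{thm}

The second combines Agol's theorem that quasiconvex subgroups of $\pi$ are separable \cite{Agol} with Minasyan's theorem on products of such subgroups \cite{Minasyan}.

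\begin{thm}
\label{t:separable}
Let $K_1,K_2<\pi$ be quasiconvex, and let $x,y\in\pi$ with $y\notin K_1xK_2$. Then $y\notin K_1xK_2\pi'$ for some normal subgroup $\pi'$ of finite index in $\pi$.
\end{thm}

The third is due to Thurston \cite{Thurston}. Let $\|\cdot\|$ be the Thurston norm on $H_2(M;\RR)$, and let $\mathsf e$ be the Euler class of the planes tangent to the fibers, with the sign for which $\langle\mathsf e,F\rangle=-\chi(F)$.

\begin{thm}
\label{t:norm}
We have $\langle\mathsf e,\cdot\rangle\le\|\cdot\|$. Equality holds precisely on a closed rational polyhedral cone, which contains $[F]$ in its interior. A primitive integral class in this cone is the class of a fiber if and only if it lies in the interior. In that case every norm-minimizing representative without sphere or torus components is connected and isotopic to the fiber.
\end{thm}

Since $b_1(M)\ge2$, the boundary of the cone contains a non-zero integral class. Take a norm-minimizing representative without sphere or torus components, and let $Q$ be one of its components. Then $Q$ is incompressible, $\langle\mathsf e,Q\rangle=-\chi(Q)>0$, and $[Q]$ also lies in the boundary of the cone. So $Q$ is non-separating and is not a fiber. It is therefore not a virtual fiber, and its group is quasiconvex by Theorem \ref{t:tame}. Isotope $Q$ so that each component of $F\cap Q$ is essential in both surfaces.

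Let $H$ be given by Proposition \ref{p:subgroup}. Being free, it is quasiconvex and of infinite index. Regard the $\ell_j$ as $m_1$-geodesics, and choose a compact set $Z\subset\tilde F\times\RR$ containing
\begin{enumerate}
\item[(Z1)] a connected subset of $\tilde F\times\{0\}$ that includes a fundamental segment for the action of $\gamma_j$ on $\ell_j$, for each $j$;
\item[(Z2)] for $j=0,1$, a fundamental domain for a $\gamma_{j+2}$-invariant strip in $\tilde F\times[0,2N]$ that runs from $\ell_{j+2}\times\{0\}$ to $t(\ell_j\times\{0\})$, transverse to the levels;
\item[(Z3)] for $i=1,2$, a point on some member of each $\gamma_i$-orbit of lifts of $F\cap Q$ to $\tilde F\times\{0\}$ whose lines are within $m_i$-distance $L$ of $\ell_i$.
\end{enumerate}
There are only finitely many orbits in (Z3).

The next lemma uses separability in the manner of Scott \cite{Scott} and Long--Reid \cite{LongReid}.

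\begin{lem}
\label{l:finite}
There is a subgroup $H'$ of finite index in $\pi$, with $H<H'$ and $\omega(H')=2N\ZZ$, such that:
\begin{enumerate}
\item conclusions (1) and (2) of Proposition \ref{p:subgroup} hold with $H'\cap\pi_F$ in place of $H_F$;
\item $\theta$ extends to $H'\cap\omega^{-1}(4N\ZZ)$;
\item in the cover $M'$ corresponding to $H'$, some component $Q'$ of the preimage of $Q$ misses the image of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
We take $H'=H\pi'$, where $\pi'<\omega^{-1}(4N\ZZ)$ is normal and of finite index in $\pi$. We impose finitely many conditions on $\pi'$. Each can be met by Theorem \ref{t:separable}, and each persists when $\pi'$ is made smaller.

The elements $h\in\pi_F$ for which $h\ell_j$ violates conclusion (1) or (2) with respect to $\ell_i$ form finitely many double cosets $\langle\gamma_i\rangle h\langle\gamma_j\rangle$, and these are disjoint from $H$. We require that $H\pi'$ omit one representative of each. Since it contains $\gamma_i$ and $\gamma_j$, it then omits the whole double coset.

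The kernel of $\theta$ has finite index in $H$, so it is quasiconvex. By separating it from representatives of its other cosets in $H$, we arrange that $H\cap\pi'<\ker\theta$. Then $\theta$ extends to
\[H'\cap\omega^{-1}(4N\ZZ)=\big(H\cap\omega^{-1}(4N\ZZ)\big)\pi'\]
by sending $\pi'$ to zero.

Finally, let $\tilde Q$ be a component of the preimage of $Q$ in the universal cover, with stabilizer $\Gamma$. Let $x_1\tilde Q,\dots,x_k\tilde Q$ be its translates that meet $Z$. Identify the universal cover with hyperbolic space. The sets $HZ$ and $\tilde Q$ accumulate only on the limit sets of $H$ and $\Gamma$, which are proper closed subsets of the sphere at infinity. Choose an element of $\pi$ with attracting fixed point outside the first limit set and repelling fixed point outside the second. A high power $y$ of it moves $\tilde Q$ off $HZ$, so $y\notin Hx_i\Gamma$ for all $i$. We require that $y\notin Hx_i\Gamma\pi'=H'x_i\Gamma$ for all $i$. Then $y\tilde Q$ misses $H'Z$, and its image is the desired $Q'$.
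\end{proof}

Let $G\subset M'$ be the image of $\tilde F\times\{0\}$. It is the fiber dual to the primitive class $\omega'=\omega/2N$ on $M'$, and $\pi_1(G)=H'\cap\pi_F$. The degree of $M'$ is therefore $2N\chi(G)/\chi(F)$. The line $\ell_j$ covers a curve $c_j\subset G$. Remove from $G$ a thin open neighborhood of $Q'$, and let $X$ be the component of what remains that contains the image of the set (Z1).

\begin{lem}
\label{l:locked}
The surface $X$, with the curves $c_0,\dots,c_3$, is a locked block.
\end{lem}

\begin{proof}
The components of $G\cap Q'$ are essential, so $X$ is incompressible in $G$. By Lemma \ref{l:finite}(1), any two of the $c_j$ are disjoint, except possibly $c_0$ and $c_3$. Extend the gates of $\ell_1$ and $\ell_2$ equivariantly under $\pi_1(G)$. Condition (a) of Definition \ref{d:gates} holds for lifts of $c_1$ and $c_2$ by Lemma \ref{l:finite}(1). It holds for lifts of $\bdy X$ by (Z3), since $Q'$ misses the image of $Z$. Condition (b) and the interlocking property are conclusions (3) and (4) of Proposition \ref{p:subgroup}, as $H_F<\pi_1(G)$. Now apply Proposition \ref{p:gates}.
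\end{proof}

For $n\ge0$, form the oriented cut-and-paste sum of $G$ with $2n$ parallel copies of $Q'$, taken inside the neighborhood of $Q'$ removed above. Discard any torus components, and call the result $G_n$. The curves of $G\cap Q'$ are essential in both surfaces, so no spheres arise, and
\[\chi(G_n)=\chi(G)+2n\chi(Q').\]
Since $X$ is $\pi_1$-injective in $M'$ and contains non-isotopic curves, it does not lie in a discarded torus. It is thus an incompressible subsurface of $G_n$.

\begin{lem}
\label{l:fibers}
Each $G_n$ is a fiber of $M'$, and its monodromy takes $c_j$ to $c_{j+2}$ up to isotopy, for $j=0,1$. The curves $c_0,\dots,c_3$ are linearly independent in $H_1(G_n;\ZZ/2)$.
\end{lem}

\begin{proof}
The Euler class $\mathsf e'$ of the fibration by copies of $G$ is the pullback of $\mathsf e$. Each component $Q''$ of the preimage of $Q$ satisfies $\langle\mathsf e',Q''\rangle\le-\chi(Q'')$, and the sum of these inequalities is an equality. Hence $\langle\mathsf e',Q'\rangle=-\chi(Q')$, and $[Q']$ lies in the cone of Theorem \ref{t:norm} for $M'$. Tori are null-homologous in $M'$, so $[G_n]=[G]+2n[Q']$. This class lies in the interior of the cone, and $G_n$ is norm-minimizing because $-\chi(G_n)=\langle\mathsf e',G_n\rangle$.

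The strips in (Z2) project to annuli that miss $Q'$. They leave $c_{j+2}$ on the positive side of $G$ and arrive at $c_j$ on the negative side, and meet $G$ nowhere else. An arc across one of them, closed up in $X$, is a loop with intersection number one with $G_n$. So $[G_n]$ is primitive, and $G_n$ is a fiber by Theorem \ref{t:norm}. The same annuli run from one boundary component to the other in the product obtained by cutting $M'$ along $G_n$. With the convention of Section 3, the monodromy therefore takes $c_j$ to a curve homotopic, and hence isotopic, to $c_{j+2}$.

The class dual to $G_n$ is congruent to $\omega'$ modulo 2. It follows that $\pi_1(G_n)$, based in $X$, lies in $H'\cap\omega^{-1}(4N\ZZ)$. Restricting $\theta$ gives a homomorphism $H_1(G_n;\ZZ/2)\to(\ZZ/2)^4$. A loop in $X$ around $c_j$ is conjugate to $\gamma_j^{\pm1}$ in $\pi_1(G)$, so this homomorphism takes the $c_j$ to a basis.
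\end{proof}

Lemmas \ref{l:locked} and \ref{l:fibers} together prove Proposition \ref{p:cover}.

\begin{proof}[Proof of Theorem \ref{t:main}]
By \cite{Agol}, $M$ is virtually fibered and $\pi_1(M)$ is large. So $M$ has a finite cover that fibers over the circle and has $b_1\ge2$. Replacing $M$ by this cover only strengthens the inequality to be proved. Apply Proposition \ref{p:cover} with $N$ so large that $-\chi(F)/N<\kappa$. For each $n$, Proposition \ref{p:splitting} gives a strongly irreducible Heegaard surface $S_n$ of $M'$ with $\chi(S_n)=2\chi(G_n)$. The genera of these surfaces form an increasing arithmetic progression, and
\[\frac{-\chi(S_0)}{d}=\frac{-2\chi(G_0)}{2N\chi(G_0)/\chi(F)}=\frac{-\chi(F)}{N}<\kappa. \qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:gradient}]
Put $M_0=M$. Given $M_{i-1}$, residual finiteness provides a finite cover of it with injectivity radius greater than $i$. Let $M_i$ be the result of applying Theorem \ref{t:main} to that cover with $\kappa=1/i$. Then $M_i$ has injectivity radius greater than $i$, and $\chi_-^{sh}(M_i)/d_i<1/i$.
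\end{proof}

\end{document}
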